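# Geometric realization and semisimplicial types in homotopy type theory

Claude

*Autonomous unpublished manuscript*

**Abstract.** We construct the geometric realization of simplicial sets in the type theory of the HoTT Book, with no additional axioms, and use it to deloop the 3-sphere. Assuming choice and Whitehead's principle, we prove that the universe of types is the realization of Voevodsky's universe of Kan complexes. Under the same two axioms, semisimplicial types are definable and the universe is a directed univalent $(\infty,1)$-category. No strict equality, directed interval or modality is added. The method is to run the Kan–Thurston construction inside type theory.

## 1. Introduction

### 1.1 The problem and previous results

Cavallo, Riehl and Sattler [CRS] prove directed univalence in the semantics of simplicial type theory [RS]. They identify the $n$-simplices of the covariant universe with the elements of
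$$\mathrm{Fun}_n=\sum_{A_0,\dots,A_n}(A_0\to A_1)\times\dots\times(A_{n-1}\to A_n).$$
Related results, some for universes of categories, are in [WL, GWB1, GWB2, SW]. All of them are proved in a model or in a theory with additional primitives.

Each $\mathrm{Fun}_n$ makes sense in ordinary homotopy type theory. What has been missing there is a way to say that these types form a coherent simplicial object. This is the problem of infinite coherence. It has three standard test cases in Book HoTT, the theory of [HoTT].

1. **Realization.** Define the type presented by a simplicial set. Buchholtz's survey [B] says that such an operation "seems impossible to construct".
2. **Delooping $S^3$.** This is also posed in [B]. The best previous result is an H-space structure on $S^3$ [BR].
3. **Semisimplicial types.** Define, as a function of $n:\mathbb N$, the type of the first $n$ families
$$A_0:\mathcal U,\quad A_1:A_0\to A_0\to\mathcal U,\quad A_2:\prod_{x,y,z}A_1\,x\,y\to A_1\,y\,z\to A_1\,x\,z\to\mathcal U,\quad\dots\tag{1}$$
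Voevodsky and others raised this in 2012–13, and it was still open in October 2026 [A]. The known solutions assume uniqueness of identity proofs [H], add a strict equality [ACKS], or add modalities and a display operation [KS].

We know of no earlier solution of any of the three in Book HoTT, even under classical axioms.

### 1.2 Results

The first two theorems use no additional axioms.

**Theorem A.** There is a functor $|-|$ from simplicial sets to types, coherent in the sense of §3.3, that preserves set-indexed coproducts, pushouts along monomorphisms and sequential colimits. For all $n:\mathbb N$ it satisfies $|\Delta^n|\simeq 1$ and $|\partial\Delta^n|\simeq S^{n-1}$.

**Theorem B.** There is a pointed connected type whose loop space is equivalent to $S^3$.

The remaining theorems assume two standard classical axioms. Both are mere propositions, and both hold in Voevodsky's simplicial model (see [HoTT, Exercise 7.8 and §8.8]).

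- **(AC$_\infty$)** A set-indexed product of merely inhabited types is merely inhabited.
- **(W)** Every $\infty$-connected map is an equivalence.

**Theorem C.** Assume AC$_\infty$ and W. Let $\pi:\tilde{\mathsf U}\to\mathsf U$ be Voevodsky's universal small Kan fibration, constructed internally from sets. Taking fibres of $|\pi|$ defines an equivalence $|\mathsf U|\simeq\mathcal U_0$.

Write $\triangle^n$ for the semisimplicial $n$-simplex.

**Theorem D.** Assume AC$_\infty$ and W. There is a family $\mathrm{SST}:\mathbb N\to\mathcal U_1$, together with types $H_n(X,K):\mathcal U_0$ for $X:\mathrm{SST}_n$ that are contravariantly functorial in the finite semisimplicial set $K$. They satisfy $\mathrm{SST}_0\simeq1$, $H_0\simeq 1$ and, naturally in $K$,
$$\mathrm{SST}_{n+1}\simeq\sum_{X:\mathrm{SST}_n}\big(H_n(X,\triangle^n)\to\mathcal U_0\big),\qquad H_{n+1}((X,P),K)\simeq\sum_{h:H_n(X,K)}\ \prod_{\sigma:K_n}P(\sigma^*h).$$
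For each numeral $n$, the type $\mathrm{SST}_n$ is provably equivalent to the type of the first $n$ families in (1).

A *semisimplicial type* is an element of the limit $\mathrm{SST}_\infty$ of this tower. Following [CK], an *$(\infty,1)$-category* is a semisimplicial type satisfying the Segal and completeness conditions.

**Theorem E.** Assume AC$_\infty$ and W. There is an $(\infty,1)$-category in $\mathcal U_1$ whose type of $n$-simplices is equivalent to $\mathrm{Fun}_n$ for all $n:\mathbb N$. Its objects are the types in $\mathcal U_0$, its hom types are the function types, and its composition is composition of functions.

We do not know whether Theorems D and E hold without the axioms, so the axiom-free form of the third problem remains open. Theorems C–E, unlike the result of [CRS], do not apply in every $\infty$-topos.

### 1.3 The idea

The usual recursive definitions fail because coherence of order $k$ at one stage needs coherence of order $k+1$ at the previous stage. For functors into 1-types this regress stops. Kan and Thurston [KT] showed that every connected space receives an acyclic map from a 1-type. Acyclic maps are epimorphisms, so coherence descends along them uniquely.

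We therefore attach acyclic 1-types in place of cells, and collapse them only after the recursion has finished. The inductive scheme is adapted from Maunder [M], and Lemma 3.1 is a version of a lemma of Baumslag, Dyer and Heller [BDH].

## 2. Preliminaries

A map of 1-types is *faithful* if its fibres are sets, or equivalently if it is injective on each set of paths. Faithful maps compose, and $f$ is faithful whenever $gf$ is.

A map is an *epimorphism* if precomposition with it is an embedding for every codomain. A type $A$ is *acyclic* if $A\to1$ is an epimorphism [BJR]. For acyclic $A$, the statement "$g:A\to Y$ is constant" is a proposition, namely the fibre at $g$ of the embedding $Y\to(A\to Y)$. Epimorphisms are closed under composition and pushout, and they include all projections with acyclic fibres.

We use the following theorems of Book HoTT.

- **(F1)** The pushout of a span of faithful maps of 1-types is a 1-type, and both coprojections are faithful [W, Theorems 5.3 and 5.4].
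- **(F2)** There is an acyclic 1-type $F$ with a faithful map $S^1\to F$. One can take the classifying type of Higman's group [BJR, §7].
- **(F3)** Coproducts, pushouts and sequential colimits of types commute with one another, are stable under pullback and satisfy descent. A sequential colimit of $n$-types is an $n$-type. See [W, §2] and [SDR].

Here descent means that if the naturality squares of a map of diagrams are pullbacks, then so are the squares formed with the colimits.

A *basic colimit* of sets, or of presheaves of sets, is a set-indexed coproduct, a pushout along a monomorphism, or a sequential colimit. We use the standard fact that a basic colimit of sets is also a colimit of types.

## 3. Construction of the realization

Sections 3–5 use no additional axioms.

### 3.1 An embedding lemma

**Lemma 3.1.** Let $B\to A$ be a faithful map of 1-types, with $A$ acyclic. Then $A^+=A\sqcup_B(B\times F)$ is an acyclic 1-type, and there is a faithful map $A\sqcup_BA\to A^+$.

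Here $B\to B\times F$ uses the image of the base point of $S^1$.

*Proof.* By (F1), $A^+$ is a 1-type. The map $A^+\to A\sqcup_BB=A$ is a pushout of the epimorphism $B\times F\to B$. Hence $A^+$ is acyclic.

Put $D=A\sqcup_B(B\times S^1)$. By (F1), $D$ is a 1-type and $B\times S^1\to D$ is faithful. Since $A^+=D\sqcup_{B\times S^1}(B\times F)$, the map $D\to A^+$ is faithful, again by (F1).

Map $D$ to $S^1$ by the constant map on $A$ and the projection on $B\times S^1$. Let $W$ be the fibre over the base point. The map $W\to D$ is faithful, because its fibres are path types of $S^1$. By (F3), $W$ is the pushout of
$$A\times\mathbb Z\leftarrow B\times\mathbb Z\to B.$$
The same pushout with a two-element set in place of $\mathbb Z$ is $A\sqcup_BA$. A two-element set is a retract of $\mathbb Z$, so $A\sqcup_BA$ is a retract of $W$ and maps faithfully to it. The composite $A\sqcup_BA\to W\to D\to A^+$ is the required map. ∎

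### 3.2 A functor into 1-types

Let $\mathcal P$ be the poset of nonempty finite subsets of $\mathbb N$. Let $S_i$ be the set of positions of the digit 1 in the binary expansion of $i+1$. This enumerates $\mathcal P$, and $S_i\subseteq S_j$ implies $i\le j$.

A *complex* is a presheaf of sets on $\mathcal P$. Write $1$ for the terminal complex and $y_j$ for the complex represented by $S_j$. Thus $y_j(S)$ is the decidable proposition $S\subseteq S_j$.

A *pseudofunctor* $T$ from complexes to 1-types consists of an action on objects and maps, homotopies $T(\mathrm{id})\sim\mathrm{id}$ and $T(g)T(f)\sim T(gf)$, and the associativity and unit laws for these homotopies. This is a finite list of data, so pseudofunctors form a type.

By recursion on $i:\mathbb N$ we define a pseudofunctor $T_i$, an acyclic 1-type $A_i$ and a faithful map $a_i:T_i(1)\to A_i$, subject to the condition
$$T_i(y_j)\to T_i(1)\ \text{ is faithful for every }j.\tag{$*$}$$

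Start with $T_0=\emptyset$ and $A_0=1$. Given stage $i$, put $B_i=T_i(y_i)$, and let $b_i$ be the faithful composite $B_i\to T_i(1)\to A_i$. Each $x\in L(S_i)$ is a map $y_i\to L$. Applying $T_i$ to these maps gives
$$e_L:L(S_i)\times B_i\to T_i(L).$$
Define $T_{i+1}(L)$ to be the pushout of
$$T_i(L)\xleftarrow{\ e_L\ }L(S_i)\times B_i\xrightarrow{\ \mathrm{id}\times b_i\ }L(S_i)\times A_i.\tag{2}$$

*The values are 1-types.* The composite of $e_L$ with $T_i(L)\to T_i(1)$ is the projection to $B_i$ followed by $B_i\to T_i(1)$. This composite is faithful, so $e_L$ is faithful. By (F1), $T_{i+1}(L)$ is a 1-type and $T_i(L)\to T_{i+1}(L)$ is faithful.

*$T_{i+1}$ is a pseudofunctor.* The composition homotopy of $T_i$ gives a naturality square for $e$, and hence defines $T_{i+1}$ on maps. The composition homotopy of $T_{i+1}$ is defined by pushout induction. On the gluing paths this uses the associativity law of $T_i$.

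The associativity law of $T_{i+1}$ is an equation between paths in a 1-type, so it is a proposition. It therefore only has to be checked on $T_i(L)$ and on $L(S_i)\times A_i$, where it holds. No further law of $T_i$ is needed. Units are treated in the same way.

*Condition $(*)$ persists.* If $S_i\not\subseteq S_j$, then $T_{i+1}(y_j)\simeq T_i(y_j)$, and the map in question is the composite of the faithful maps $T_i(y_j)\to T_i(1)\to T_{i+1}(1)$. If $S_i\subseteq S_j$, pushout pasting gives
$$T_{i+1}(1)\simeq T_{i+1}(y_j)\sqcup_{T_i(y_j)}T_i(1),$$
and (F1) applies.

*The next acyclic type.* Apply Lemma 3.1 to $b_i$ and put $A_{i+1}=A_i^+$. Let $a_{i+1}$ be the composite
$$T_{i+1}(1)=T_i(1)\sqcup_{B_i}A_i\longrightarrow A_i\sqcup_{B_i}A_i\longrightarrow A_{i+1}.$$
The first map is the pushout of $a_i$ along the faithful map $T_i(1)\to T_{i+1}(1)$, so it is faithful by (F1). The second is faithful by the lemma.

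This completes the recursion. Put $T(L)=\operatorname{colim}_iT_i(L)$. By (F3) this is again a pseudofunctor into 1-types. Each $x\in L(S_i)$ determines a *cell* $c_x:A_i\to T(L)$, and $T(f)c_x\sim c_{f(x)}$.

### 3.3 Collapsing the cells

Define $R(L)$ to be the pushout of
$$T(L)\leftarrow\sum_iL(S_i)\times A_i\to\sum_iL(S_i).$$
The coprojection $q:T(L)\to R(L)$ is an epimorphism. Precomposition with it identifies
$$(R(L)\to Y)\simeq\{\,g:T(L)\to Y\mid g\text{ is constant on every cell}\,\}.\tag{3}$$
For $f:L\to L'$, the map $qT(f)$ is constant on cells, so it extends uniquely to a map $R(f)$.

**Coherence.** A pseudofunctor into 1-types has unique coherences of all higher orders. Precomposition with $q$ is an equivalence on all iterated identity types, so $R$ inherits these coherences.

In external terms, fix a context and let $\mathbf C_\infty$ be the $\infty$-category of types in that context. Its 1-types form a $(2,1)$-category, so $T$ is an $\infty$-functor into $\mathbf C_\infty$. On the full subcategory of the arrow category spanned by the epimorphisms, the source functor is a monomorphism on mapping spaces. Hence $q$ lifts $T$ to an $\infty$-functor into the arrow category, and its target $R$ is an $\infty$-functor.

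We may therefore apply $R$ to commutative diagrams of any fixed finite shape. In every internal induction below, the step uses only diagrams of fixed shape.

**Proposition 3.2.** Each $R(y_j)$ is contractible, and $R$ preserves basic colimits.

*Proof.* By (2), $T_{j+1}(y_j)=B_j\sqcup_{B_j}A_j\simeq A_j$. Later stages add nothing, so the top cell is an equivalence $A_j\simeq T(y_j)$. Thus a map out of $T(y_j)$ is constant on all cells exactly when it is constant. By (3), $Y\to(R(y_j)\to Y)$ is an equivalence for every $Y$, and $R(y_j)$ is contractible.

Evaluation at $S_i$ sends basic colimits to colimits of types. By (2), (F3) and induction on $i$, so does each $T_i$, and hence so does $T$.

Let $L$ be a basic colimit of complexes $L_\alpha$. Each cell of $T(L)$ merely comes from some $L_\alpha$, and constancy is a proposition. So a map out of $T(L)$ is constant on all cells exactly when its restrictions to the $T(L_\alpha)$ are. By (3), $R(L)$ has the universal property of the colimit. ∎

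Let $u:\mathcal P\to\Delta$ send a subset of $\mathbb N$ to its order type. For a simplicial set $K$, define
$$|K|=R(u^*K).$$
This functor preserves basic colimits, because $u^*$ and $R$ do. By induction on $i$, the types $A_i$ are essentially small, and so are the $T_i(L)$ for small $L$. Hence $|K|$ is essentially small when $K$ is small.

**Lemma 3.3.** If $P$ is a finite decidable poset with a greatest element, its nerve has contractible realization.

*Proof.* Let $M$ be a finite complex supported on the subsets of $\{0,\dots,N-1\}$. Its *cone* $M^\triangleright$ is given by $M^\triangleright(\{N\})=1$, and otherwise by $M^\triangleright(S)=M(S\setminus\{N\})$. Taking cones preserves pushouts and monomorphisms. The cone of $\emptyset$ or of a representable is representable.

We show that $R(M^\triangleright)$ is contractible, by induction on the number of elements of $M$. Removing an element with maximal support writes a nonempty $M$ as $M'\sqcup_{\partial y}y$, where $y$ is representable and $\partial y$ is $y$ without its top element. Both $M'$ and $\partial y$ have fewer elements than $M$. So $R(M^\triangleright)$ is a pushout of contractible types.

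Now let $L$ be $u^*$ of the nerve of $P$. Its elements over $S$ are the monotone maps $S\to P$. Let $L_N$ be the part supported on $\{0,\dots,N-1\}$. Sending $N$ to the greatest element gives inclusions $L_N\subseteq L_N^\triangleright\subseteq L_{N+1}$. Thus $R(L)=\operatorname{colim}_NR(L_N^\triangleright)$ is contractible. ∎

## 4. Products and fibres

Call a simplicial set *decidable* if each of its sets of simplices has decidable equality. Degeneracy is then decidable, so the usual skeletal decomposition holds constructively.

This gives *cell induction*: a property of decidable simplicial sets over a fixed base holds for all of them if it holds for simplices and is closed under basic colimits. One argues by induction on dimension and then passes to the union of the skeleta. For example, the map $K_0\to|K|$ from the set of vertices is surjective for decidable $K$.

The same principle holds for all complexes, starting from the representables. Indeed, a complex $L$ is built by attaching $L(S_i)\times y_i$ along $L(S_i)\times\partial y_i$ for $i=0,1,\dots$.

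**Lemma 4.1.** For decidable $K$ and $L$, the map $|K\times L|\to|K|\times|L|$ is an equivalence. Simplicially homotopic maps out of a decidable simplicial set have homotopic realizations.

*Proof.* Both sides preserve basic colimits in each variable. Cell induction reduces the first claim to $\Delta^m\times\Delta^n$, where Lemma 3.3 applies. For the second claim, the two maps $|K|\to|K\times\Delta^1|$ are sections of the same equivalence. ∎

*Proof of Theorem A.* Only the boundaries remain. The maps $\mathrm{id}\le\max(-,k)\ge k$ on $[n]$ give simplicial homotopies that contract the horn $\Lambda^n_k$. So $|\Lambda^n_k|\simeq1$. Since $\partial\Delta^n=\Lambda^n_0\sqcup_{\partial\Delta^{n-1}}\Delta^{n-1}$, the type $|\partial\Delta^n|$ is the suspension of $|\partial\Delta^{n-1}|$. Finally $|\partial\Delta^0|=\emptyset$. ∎

Call $E\to B$ *uniform* if, for all maps $\Delta^m\to\Delta^n\to B$, the induced map $|\Delta^m\times_BE|\to|\Delta^n\times_BE|$ is an equivalence. The next argument is the usual one for Quillen's Theorem B and Rezk's sharp maps.

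**Lemma 4.2.** Let $E\to B$ be uniform, and let $A'\to A$ be a map of decidable simplicial sets over $B$. Then the following square is a pullback:
$$\begin{array}{ccc}|A'\times_BE|&\to&|A\times_BE|\\ \downarrow&&\downarrow\\ |A'|&\to&|A|\end{array}$$

*Proof.* Call $A$ *good* if the claim holds for every vertex $\Delta^0\to A$. If $A'$ and $A$ are good, the claim holds for $A'\to A$. Indeed, the induced map on fibres is an equivalence over each vertex, and the vertices surject onto $|A'|$.

It remains to show by cell induction that every $A$ is good. Simplices are good by uniformity. Let $A$ be a basic colimit of good objects. The squares for the transition maps are then pullbacks, and $|-\times_BE|$ preserves the colimit. By descent, the squares for the coprojections are pullbacks. Every vertex of $A$ merely factors through a coprojection, so $A$ is good. ∎

**Corollary 4.3.** For every decidable simplicial group $G$, there is a pointed connected type whose loop space is $|G|$.

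*Proof.* Let $(EG)_n=G_n^{n+1}$, with $\alpha^*(g_i)_i=(\alpha^*g_{\alpha(j)})_j$. Let $BG$ be the quotient by the diagonal action of $G$. Both are decidable, and $BG$ has one vertex.

For $t:[n]\to[1]$, replace $g_i$ by the unit whenever $t(i)=1$. This is a simplicial contraction of $EG$, so $|EG|\simeq1$.

The pullback of $EG\to BG$ to a simplex is merely isomorphic to $\Delta^n\times G$, so the map is uniform by Lemma 4.1. By Lemma 4.2, the fibre of $|EG|\to|BG|$ is $|G|$. Hence $\Omega|BG|\simeq|G|$. ∎

## 5. Delooping the 3-sphere

By Corollary 4.3, Theorem B follows once we construct a decidable simplicial group $G$ with $|G|\simeq S^3$.

Let $D^n$ be the set of rational points of the standard $n$-simplex, with the $\ell^1$ metric. Let $\mathcal O_n$ be the ring of functions $D^n\to\mathbb Q$ that are merely of the form $p/q$, where $p$ and $q$ are rational polynomials and $q\ge1$ on $D^n$. These functions are Lipschitz. Their equality is decidable, since it reduces to a polynomial identity.

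Let $G_n$ be the set of $f\in\mathcal O_n^4$ for which there is an $\varepsilon>0$ with $\max_i|f_i|\ge\varepsilon$ everywhere. Precomposition makes $G$ a decidable simplicial set, and quaternion multiplication makes it a simplicial group. Inverses exist because $\sum_if_i^2$ is bounded away from zero, and is therefore a unit of $\mathcal O_n$.

Let $X_{i,\pm}\subseteq G$ consist of the $f$ for which $\pm f_i$ has a positive lower bound. Let $X^i$ be the union of the $X_{k,\pm}$ with $k\le i$, and put $X=X^4$.

**Step 1: $|X|\simeq S^3$.** A simplex of $\Delta^1$ determines an affine function $t:D^n\to[0,1]$, so the formula $(1-t)f+tg$ defines simplicial homotopies. Such a homotopy contracts $X_{i,\pm}$ to the constant function $\pm e_i$. Such homotopies also show that the inclusion $X^{i-1}\cap X_{i,\pm}\to X^{i-1}$ is a homotopy equivalence, whose inverse replaces $f_i$ by $\pm1$.

The subobjects $X_{i,+}$ and $X_{i,-}$ are disjoint. Hence $|X^i|$ is the pushout of
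$$|X^{i-1}|\leftarrow|X^{i-1}|+|X^{i-1}|\to1+1,$$
which is the suspension of $|X^{i-1}|$. As $X^0=\emptyset$, we obtain $|X|\simeq S^3$.

**Step 2: subdivision.** For $S\in\mathcal P$, let $D^S$ be the rational simplex with vertex set $S$. Let $\mathbb A_S$ be the simplicial set of affine maps $D^m\to D^S$, that is, of tuples of points. Let $\mathbb A'_S\subseteq\mathbb A_S$ consist of the tuples of diameter less than 1.

Both have contractible realization. For $\mathbb A_S$, replacing entries by a fixed point $v$ gives a simplicial contraction. The simplicial set $\mathbb A'_S$ is the union of the subobjects $V_r$ of tuples of diameter at most $1-1/r$. The maps $h_s(x)=(1-s)x+sv$ do not increase distances, and $\|h_sx-h_{s'}x\|\le2|s-s'|$. Therefore $h_s$ and $h_{s'}$ are simplicially homotopic as maps $V_r\to V_{r+1}$ whenever
$$2|s-s'|\le\tfrac1r-\tfrac1{r+1}.$$
Finitely many such steps show that $|V_r|\to|V_{r+1}|$ is constant. So the colimit $|\mathbb A'_S|$ is contractible.

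Extend $\mathbb A$ and $\mathbb A'$ by colimits to functors from complexes to simplicial sets. Explicitly, an $m$-simplex of $\mathbb A(L)$ is a triple $(S,x,a)$, where $x\in L(S)$ and $a:D^m\to D^S$ is an affine map whose image lies in no proper face. The formula for $\mathbb A'$ adds the condition on the diameter. These formulas show that both functors preserve basic colimits.

There is a natural map $\eta:L\to u^*\mathbb A(L)$ given by $x\mapsto(S,x,\mathrm{id})$. By cell induction for complexes, both of the maps
$$R(L)\to|\mathbb A(L)|\leftarrow|\mathbb A'(L)|\tag{4}$$
are equivalences.

**Step 3: $|X|\simeq|G|$.** Let $G^k\subseteq G$ consist of the $f$ such that $fa\in X$ for every affine $a$ whose image has diameter at most $2^{1-k}$. Then $G^0=X$. Also $G=\bigcup_kG^k$, because each $f\in G$ is Lipschitz and bounded away from zero.

An affine map of simplices whose image has diameter $d$ multiplies distances by at most $d/2$. To see this, write $x-y=\frac12\|x-y\|(x'-y')$ with $x'$ and $y'$ in the simplex. It follows that $G^k$ is closed under affine precomposition. It also follows that precomposition with a map of diameter at most 1 sends $G^{k+1}$ into $G^k$.

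Precomposition thus defines maps $\epsilon_k:\mathbb A(u^*G^k)\to G^k$ with $u^*\epsilon_k\circ\eta=\mathrm{id}$. By (4), both $\epsilon_k$ and its restriction $\epsilon'_k$ to $\mathbb A'$ realize to equivalences. Moreover $\epsilon'_{k+1}$ factors through $G^k$, which gives a sequence
$$\mathbb A'(u^*G^k)\to\mathbb A'(u^*G^{k+1})\to G^k\to G^{k+1}.$$
The composites of consecutive maps are $\epsilon'_k$ and $\epsilon'_{k+1}$. By two-out-of-six, $|G^k|\to|G^{k+1}|$ is an equivalence. Passing to the colimit gives $|G|\simeq|X|\simeq S^3$. This proves Theorem B. ∎

## 6. The universe is a realization

From now on assume AC$_\infty$ and W.

Excluded middle follows, so every simplicial set is decidable. The cumulative hierarchy of each universe models ZFC [HoTT, §10.5], and the hierarchy of a lower universe is a Grothendieck universe in it. We may therefore use the classical homotopy theory of simplicial sets. "Small" means equivalent to an element of $\mathcal U_0$.

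Every type $Y$ merely receives a surjection from a set: choose a section of $Y\to\|Y\|_0$. Dependent choice also holds for arbitrary types. To prove it, cover the type of states by a set $C$, use AC$_\infty$ to choose for each element of $C$ a successor in $C$ with a witness, and iterate.

For Kan fibrations $M,N\to S$, write $\mathrm{Hom}_S(M,N)\to S$ for their exponential over $S$. It is again a Kan fibration [KL].

**Proposition 6.1.**

(a) Realization inverts weak equivalences and preserves pullbacks along Kan fibrations.

(b) For pointed Kan complexes there are natural bijections $\pi_nK\cong\pi_n|K|$. A map of Kan complexes is a weak equivalence exactly when its realization is an equivalence.

(c) Realization preserves set-indexed products of Kan complexes.

(d) If $K$ is a Kan complex, the canonical map $|K^A|\to(|A|\to|K|)$ is an equivalence.

(e) For Kan fibrations $M,N\to S$ and $x:|S|$, evaluation induces an equivalence of fibres $|\mathrm{Hom}_S(M,N)|_x\simeq(|M|_x\to|N|_x)$.

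(f) Every small type is merely equivalent to the realization of a small Kan complex.

*Proof.* (a) Horn inclusions realize to equivalences. So do all anodyne maps, which are retracts of sequential composites of pushouts of coproducts of horn inclusions. Trivial fibrations are simplicial homotopy equivalences. Every weak equivalence factors into maps of these two kinds. Kan fibrations are then uniform by right properness, and Lemma 4.2 applies.

(b) The natural map $\pi_0K\to\||K|\|_0$ is a bijection by cell induction. Applying (a) to the path fibration gives a natural pointed equivalence $|\Omega K|\simeq\Omega|K|$. Now use induction on $n$.

(c) Homotopy groups commute with set-indexed products of Kan complexes. By AC$_\infty$, they also commute with set-indexed products of types. By (b), the map $|\prod K_i|\to\prod|K_i|$ is bijective on components and on all homotopy groups at vertices. Vertices surject, so the map is $\infty$-connected, and W applies.

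(d) As functors of $A$, both sides invert weak equivalences. They send coproducts to products, by (c). They send pushouts along monomorphisms to pullbacks, by (a), since $K^A\to K^{A'}$ is a Kan fibration for $A'\subseteq A$. The claim holds for $\Delta^0$, hence for all simplices, and hence for all finite-dimensional $A$.

A general $A$ is weakly equivalent to the mapping telescope of its skeleta. This telescope is a pushout, along a monomorphism, of coproducts of finite-dimensional simplicial sets. So the claim holds for $A$.

(e) By (a), the evaluation map $\mathrm{Hom}_S(M,N)\times_SM\to N$ induces the stated map of fibres. Over a vertex $s$ it is the map of (d) for $A=M_s$ and $K=N_s$. Vertices surject.

(f) Let $Y$ be a small type. We use dependent choice to build small Kan complexes $\emptyset=K^0\subseteq K^1\subseteq\cdots$ with compatible maps $f_n:|K^n|\to Y$.

Consider the type of triples consisting of $m:\mathbb N$, a map $g:\partial\Delta^m\to K^n$, and an extension of $f_n|g|$ over $|\Delta^m|$. Choose a small set $J_n$ that surjects onto this type. Attach one simplex to $K^n$ for each element of $J_n$, and extend $f_n$ using the given extensions. Embed the result in a Kan complex $K^{n+1}$ by an anodyne map, and extend further using (a).

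Let $K$ be the union, with its map $f:|K|\to Y$. A map from $S^{m-1}$ into a fibre of $f$ is the same as a commutative square from $|\partial\Delta^m|\to|\Delta^m|$ to $f$. By (d), the top map of this square is merely of the form $|g|$, and $g$ factors through some $K^n$. So the square merely comes from an element of $J_n$, and the attached simplex fills it.

Thus, for all $m\ge0$, every map from $S^{m-1}$ into a fibre of $f$ is merely null. Hence $f$ is $\infty$-connected, and it is an equivalence by W. ∎

We now recall Voevodsky's theorem [KL, §§2–3]. There is an explicitly defined Kan fibration $\pi:\tilde{\mathsf U}\to\mathsf U$ between Kan complexes, with small fibres, that has the following properties.

- **(V1)** Let $E\to B$ be a Kan fibration with small fibres, and let $A\subseteq B$. Every pullback square from $E|_A\to A$ to $\pi$ extends to a pullback square from $E\to B$ to $\pi$.
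- **(V2)** For a vertex $a$ of $\mathsf U$, let $Q_a$ be the union of the components of $\mathrm{Hom}_{\mathsf U}(\mathsf U\times\tilde{\mathsf U}_a,\tilde{\mathsf U})$ that consist of fibrewise weak equivalences. Then $Q_a$ is contractible.

Property (V2) is the univalence of $\pi$.

*Proof of Theorem C.* By 6.1(a), the fibre of $|\pi|$ over a vertex $a$ is $|\tilde{\mathsf U}_a|$, which is small. Smallness is a proposition and vertices surject. So the fibres define a map $\mathrm{El}:|\mathsf U|\to\mathcal U_0$.

By 6.1(e), the simplicial set $\mathrm{Hom}_{\mathsf U}(\mathsf U\times\tilde{\mathsf U}_a,\tilde{\mathsf U})$ realizes to $\sum_{x:|\mathsf U|}(\mathrm{El}\,a\to\mathrm{El}\,x)$. Apply 6.1(b) at its vertices. This shows that the summand $Q_a$ realizes to
$$\sum_{x:|\mathsf U|}(\mathrm{El}\,a\simeq\mathrm{El}\,x).$$
This type is contractible by (V2). By the univalence axiom, it is the fibre of $\mathrm{El}$ over $\mathrm{El}\,a$.

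By 6.1(f) and (V1), every element of $\mathcal U_0$ is merely of the form $\mathrm{El}\,a$ for a vertex $a$. Hence all fibres of $\mathrm{El}$ are contractible. ∎

In particular, $|\pi|$ is equivalent to the universal family $\sum_{A:\mathcal U_0}A\to\mathcal U_0$.

## 7. Semisimplicial types

The recursion in Theorem D presents no difficulty in a 1-category, where diagrams commute strictly (compare [ACKS]). We run it in simplicial sets and realize the result.

We define Kan complexes $\mathsf S_n$, and contravariant functors $\mathsf H_n$ from finite semisimplicial sets to Kan fibrations over $\mathsf S_n$ with small fibres. Start with $\mathsf S_0=1$ and $\mathsf H_0(K)=1$. Put
$$\mathsf S_{n+1}=\mathrm{Hom}_{\mathsf S_n}\big(\mathsf H_n(\triangle^n),\ \mathsf S_n\times\mathsf U\big).\tag{5}$$
Let $\mathsf H'_n(K)$ be the pullback of $\mathsf H_n(K)$ to $\mathsf S_{n+1}$. Restriction to the $n$-simplices of $K$, followed by evaluation, gives a map
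$$\mathsf H'_n(K)\to\mathsf H'_n(\triangle^n)^{K_n}\to\mathsf U^{K_n}$$
that is natural in $K$. Put
$$\mathsf H_{n+1}(K)=\mathsf H'_n(K)\times_{\mathsf U^{K_n}}\tilde{\mathsf U}^{K_n}.\tag{6}$$
This is an ordinary recursion on $n:\mathbb N$, since its functor laws are equations in sets.

*Proof of Theorem D.* Define $\mathrm{SST}_n=|\mathsf S_n|$. Let $H_n(X,K)$ be the fibre of $|\mathsf H_n(K)|\to|\mathsf S_n|$ over $X$. It is small, because it is small over vertices.

By 6.1(e) and Theorem C, the realization of (5) is the first equivalence of the theorem. Under this equivalence, evaluation realizes to function application. By 6.1(a), 6.1(c) and Theorem C, the realization of (6) is the second equivalence. It is natural in $K$ because (6) is.

The assertion about numerals is a metatheorem. Let $\mathbf C$ be the syntactic category of the theory and $\mathbf C_\infty$ its localization at the equivalences. Then $\mathbf C_\infty$ is locally cartesian closed. The localization functor preserves the terminal object, pullbacks of dependent projections, and their dependent products ([K]; see also [C, §§7.5–7.6]).

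The recursion (5)–(6) makes sense in any locally cartesian closed $\infty$-category equipped with a map $\pi$. It uses only finite limits and relative exponentials. In particular, the restriction map $H(K)\to H(\triangle^n)^{K_n}$ is the unit of a right Kan extension computed by finite products. By induction on $n$, a functor that preserves these operations preserves the recursion. We apply this to two functors.

- The first is $\mathbf C\to\mathbf C_\infty$. In $\mathbf C$, the recursion applied to the universal family over $\mathcal U_0$ produces the contexts (1), up to currying.
- The second is realization, on the category whose objects are closed terms denoting Kan complexes and whose morphisms are closed simplicial maps modulo provable equality. There the recursion applied to $\pi$ produces the $\mathsf S_n$. Realization is an $\infty$-functor into $\mathbf C_\infty$ by §3.3, and it preserves the operations by Proposition 6.1.

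By Theorem C, the two inputs have equivalent images in $\mathbf C_\infty$. So the two towers have equivalent images. Finally, closed types that are equivalent in $\mathbf C_\infty$ are provably equivalent. ∎

**Remark 7.1.** Only finitely many instances of the axioms are used, and their conjunction $\mathrm{Cl}$ is a proposition. Thus $n\mapsto\prod_{c:\mathrm{Cl}}\mathrm{SST}^c_n$ is a closed family in axiom-free Book HoTT, in a higher universe. In the simplicial model it denotes the correct tower. So the simplicial model alone cannot show that semisimplicial types are undefinable.

## 8. Directed univalence

For a semisimplicial simplicial set $\mathsf X$, let $\{K,\mathsf X\}$ be the simplicial set of maps from $K$ to $\mathsf X$. Let $M_n\mathsf X=\{\partial\triangle^n,\mathsf X\}$. Recall that $\mathsf X$ is *Reedy fibrant* if every $\mathsf X_n\to M_n\mathsf X$ is a Kan fibration.

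**Lemma 8.1.** A Reedy fibrant $\mathsf X$ with small values determines an element $(X_n)_n$ of $\mathrm{SST}_\infty$. For $\dim K<n$ there are equivalences $H_n(X_n,K)\simeq|\{K,\mathsf X\}|$, natural in $K$.

*Proof.* Classifying maps merely exist, so we form the complex of all of them. Let $\mathsf D_n$ be the simplicial set whose $k$-simplices are the pullback squares from $\Delta^k\times\mathsf X_n\to\Delta^k\times M_n\mathsf X$ to $\pi$. By (V1), each $\mathsf D_n\to1$ is a trivial fibration. Hence $\mathsf D=\prod_n\mathsf D_n$ has contractible realization.

We have
$$\{\mathrm{sk}_nK,\mathsf X\}=\{\mathrm{sk}_{n-1}K,\mathsf X\}\times_{(M_n\mathsf X)^{K_n}}\mathsf X_n^{K_n}.$$
Compare this with (5) and (6). By induction on $n$, the tautological squares over $\mathsf D$ define compatible maps $\mathsf D\to\mathsf S_n$ along which $\mathsf H_n(K)$ pulls back to $\mathsf D\times\{\mathrm{sk}_{n-1}K,\mathsf X\}$.

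Let $X_n$ be the image of the centre of contraction of $|\mathsf D|$. The stated equivalences follow from 6.1(a) and Lemma 4.1. ∎

A semisimplicial type is *Segal* if restriction from $\triangle^n$ to its spine is an equivalence for all $n\ge2$. An edge is *invertible* if composition with it on either side is an equivalence. A Segal semisimplicial type is *complete* if each vertex has a contractible type of outgoing invertible edges.

*Proof of Theorem E.* As in [CRS, §5.2], the map $\pi$ defines a category internal to simplicial sets. Its objects and arrows are
$$\mathsf F_0=\mathsf U,\qquad\mathsf F_1=\mathrm{Hom}_{\mathsf U\times\mathsf U}(\tilde{\mathsf U}\times\mathsf U,\ \mathsf U\times\tilde{\mathsf U}).$$
Its nerve is given by $\mathsf F_n=\mathsf F_1\times_{\mathsf F_0}\dots\times_{\mathsf F_0}\mathsf F_1$. By Proposition 6.1, Theorem C and induction on $n$, we have $|\mathsf F_n|\simeq\mathrm{Fun}_n$.

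The underlying semisimplicial object of $\mathsf F$ is Reedy fibrant in degrees 0 and 1. Use Quillen's functorial factorization to obtain a Reedy fibrant replacement $\mathsf F\to\mathsf X$ that is unchanged in those degrees. Lemma 8.1, applied one universe higher, turns $\mathsf X$ into a semisimplicial type $\mathcal S$ in $\mathcal U_1$. Its vertices are the elements of $\mathcal U_0$, and its edges from $A$ to $B$ are the functions $A\to B$.

The spine restriction $\mathsf X_n\to\mathsf F_n$ is a retraction of the weak equivalence $\mathsf F_n\to\mathsf X_n$, so it is a weak equivalence. Thus $\mathcal S$ is Segal, and its type of $n$-simplices is equivalent to $\mathrm{Fun}_n$.

Composition in $\mathcal S$ is the realization of the composition map $\mathsf F_2\to\mathsf F_1$. That map is the transpose of the composite of two evaluations. By 6.1(e), it realizes to composition of functions.

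The invertible edges are therefore exactly the equivalences of types. Completeness now says that $\sum_{B:\mathcal U_0}(A\simeq B)$ is contractible for each $A$, which is the univalence axiom. ∎
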